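\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{Convention}[Theorem]{Convention}
\newtheorem{Fact}[Theorem]{Fact}
\newenvironment{Proof}[1][Proof]
 {\begin{trivlist}\item[\hskip\labelsep{\bf #1.}]}
 {\hfill$\Box$\end{trivlist}}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}}
\newcommand{\R}{\mathbf R}
\newcommand{\Sc}{\mathcal S}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Cylindrical ends and the Kazdan--Warner problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The scalar curvature of a metric in a given conformal class satisfies
certain sign conditions. We determine all closed conformal manifolds of
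nonnegative Yamabe constant on which these conditions are also sufficient.
In dimension $n\geq4$, \emph{every} positive conformal class omits a
$C^2$-open set of positive functions. In dimension $n\geq5$, \emph{every}
scalar-flat conformal class omits a $C^2$-open set of sign-changing
functions of negative mean. Thus a question of Kazdan and Warner has a
negative answer in all dimensions left open by Escobar and Schoen. No
symmetry or conformal flatness is assumed: the obstruction comes from
\emph{translation along the cylindrical ends} of the punctured manifold.
Along the way we prove an \emph{a priori bound} in regions where the
prescribed function is sufficiently subharmonic.
{\sc Key words:} \emph{prescribed scalar curvature, Kazdan--Warner
obstruction, cylindrical ends, blow-up analysis.}
\end{abstract}

\section{Introduction}
This paper shows that obstructions to prescribing scalar curvature, familiar
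from the round sphere, are present in every nonnegative conformal class
outside the lowest dimensions. We begin with the problem and its history.

\head{1.1. The Kazdan--Warner problem.}
Let $M$ be a closed connected manifold of dimension $n\geq3$, and $C$ a
conformal class on $M$ with Yamabe constant $Y_C(M)$. One wants to describe
the set
$$
\Sc(C)=\{R_g\mid g\in C\}\subset C^\infty(M)
$$
of its scalar curvature functions. Each $K\in\Sc(C)$ satisfies the following
\emph{sign conditions}, see \cite{KW2}.
\begin{enumerate}
\item[{\bf (P)}] If $Y_C(M)>0$, then $K$ is positive somewhere.
\item[{\bf (Z)}] If $Y_C(M)=0$ and $g\in C$ is scalar-flat, then either
$K\equiv0$, or $K$ changes sign and $\int_MK\,d\sigma_g<0$.
\end{enumerate}
Kazdan and Warner \cite{KW3} proved that a function satisfying these
conditions belongs to $\Sc(C)$ after composition with a diffeomorphism. On
the round sphere the diffeomorphism is needed, since they found an
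obstruction coming from conformal vector fields \cite{KW2}. This obstruction
extends to other manifolds \cite{BoE}, but a generic conformal class has no
such fields. Moreover, on surfaces the analogous sign conditions do suffice
for the projective plane \cite{Mo} and in Euler characteristic zero
\cite{KW1}. This leads to the following question, which goes back to
\cite{KW2}; see \cite[Chapter 6]{Au} for a survey.

\head{Problem.} {\it Let $Y_C(M)\geq0$, and assume that $(M,C)$ is not the
round sphere. Does every smooth function satisfying the sign conditions
belong to $\Sc(C)$?}

\head{1.2. Earlier results.}
Escobar and Schoen \cite{ES} proved the following.
\begin{enumerate}
\item[$\bullet$] The answer is yes if $Y_C(M)>0$ and $n=3$.
\item[$\bullet$] The answer is yes if $Y_C(M)=0$ and $n=3,4$.
\item[$\bullet$] Let $C$ be positive, locally conformally flat and not the
round sphere. Then a function satisfying (P) belongs to $\Sc(C)$ provided
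that its derivatives of orders $1,\dots,n-2$ vanish at a maximum point.
\end{enumerate}
Later existence theorems in higher dimensions also require flatness,
pinching or Morse-theoretic hypotheses, see \cite{Au,BCCH,MM}.

In the other direction, Bianchi and Egnell \cite{BiE} and Bianchi \cite{Bi}
found rotationally symmetric functions on the round sphere which are not
scalar curvatures and which escape the Kazdan--Warner obstruction. The even
ones descend to the round projective space. Malchiodi and Mayer \cite{MM}
gave further examples on the sphere, with prescribed Morse structure. These
arguments use the conformal group of $S^n$. We know of no earlier
counterexample for a general positive class, or for any scalar-flat class.

\head{1.3. Positive conformal classes.}
We call a smooth function $f\geq0$ a \emph{well} if it has a zero and its
Hessian is positive definite at each zero. A well is \emph{admissible} if
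$\Delta_gf<0$ at each critical point where $f>0$. Here
$\Delta_g=\dv_g\nabla$, and the condition is independent of $g\in C$. Every
positive class has admissible wells (Lemma \ref{wells}).

\head{Theorem A.} {\it Let $n\geq4$ and $Y_C(M)>0$, and let $f$ be an
admissible well. For each sufficiently large $s$ there is a
$C^2$-neighborhood $\mathcal U$ of $f$ such that
$$
F^{-s}\notin\Sc(C)\quad\mbox{for every smooth positive } F\in\mathcal U .
$$
In particular, $\Sc(C)$ omits a nonempty $C^2$-open set of positive
functions, which contains $(f+\delta)^{-s}$ for all small $\delta>0$.}

\head{1.4. Scalar-flat conformal classes.}
Here admissibility is not needed.

\head{Theorem B.} {\it Let $n\geq5$ and $Y_C(M)=0$, and let $f$ be a well.
Then some $C^2$-neighborhood of $-f$ is disjoint from $\Sc(C)$. In
particular, for all small $\delta>0$ the function $\delta-f$ satisfies
{\rm (Z)} and does not belong to $\Sc(C)$.}
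\medskip

The preprint \cite{Xu} asserts that (Z) is sufficient in all dimensions.
Theorem B shows that this fails for $n\geq5$, already on flat tori.
Combining Theorems A and B with \cite{ES} and with the obstruction on $S^3$,
we obtain the complete answer to the Problem.

\head{Theorem C.} {\it Let $n\geq3$ and $Y_C(M)\geq0$. The sign conditions
characterize $\Sc(C)$ if and only if {\bf either}
\begin{enumerate}
\item[{\bf (a)}] $Y_C(M)>0$, $n=3$ and $(M,C)$ is not the round sphere,
{\bf or}
\item[{\bf (b)}] $Y_C(M)=0$ and $n=3,4$.
\end{enumerate}}

\head{1.5. Functions with a flat maximum.}
Near a conformally flat point the obstruction persists for degenerate maxima.

\head{Theorem D.} {\it Let $C$ be conformally flat near a point $o$, and let
$k\geq1$ be an integer.
\begin{enumerate}
\item[{\bf (a)}] If $Y_C(M)>0$ and $2k\leq n-2$, there is a smooth positive
$K\notin\Sc(C)$ whose only maximum point is $o$ and whose derivatives of
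orders $1,\dots,2k-1$ vanish at $o$.
\item[{\bf (b)}] If $Y_C(M)=0$ and $2k<\frac{n(n-2)}{n+2}$, there is a smooth
sign-changing $K\notin\Sc(C)$ which satisfies {\rm (Z)} and has the same two
properties.
\end{enumerate}}

\noindent
At a maximum the first nonvanishing derivative has even order. Hence (a)
shows that the flatness hypothesis of Escobar and Schoen quoted above is
optimal in every class to which their theorem applies.

\head{1.6. The role of cylindrical ends.}
Our argument has a parallel in the work of Akutagawa and Botvinnik \cite{AB} on
manifolds with ends $(Z\times[0,\infty),h+dt^2)$. They control the Yamabe
equation there by two features of the model $Z\times\R$. One is its
invariance under translation in $t$. The other is the first eigenvalue of
the slice operator $\mathcal L_h=-\frac{4(n-1)}{n-2}\Delta_h+R_h$, which
governs exponential decay. For the round slice $S^{n-1}$ the decay rate is
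$a=\frac{n-2}2$.

These two features also appear in our proof of nonexistence. Removing the peaks of $K$
turns $M$ into a manifold with asymptotically cylindrical ends, along which
$K$ increases. Translation is then an approximate conformal symmetry, and it
yields an approximate Kazdan--Warner identity. If $K$ approaches its limit
like $e^{-2kt}$, the main term of this identity has weight $e^{-2kt}$. The
compact part of $M$ is felt on the ends only with weight $e^{-2at}$. The main
term wins for sharp peaks when $k\leq a$; for $k=1$ this reads $n\geq4$.

When $K>0$, a solution might also concentrate far from the peaks, for
instance at the saddle points forced by the topology of $M$. This is excluded
by the next theorem. We write $L_g=-\Delta_g+\frac{n-2}{4(n-1)}R_g$.

\head{Theorem E.} {\it Let $n\geq4$ and $R_g>0$. There is a constant
$A=A(M,g)\geq0$, equal to zero if $n\geq5$, with the following property. Let
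$K_j\geq0$ and $u_j>0$ be smooth functions on $M$ with
$L_gu_j=K_ju_j^{\frac{n+2}{n-2}}$. Assume that $K_j\to K_\infty$ in
$C^2_{\rm loc}(\Omega)$ for an open set $\Omega$, where
$$
K_\infty>0\quad\mbox{and}\quad\Delta_gK_\infty>AK_\infty
\quad\mbox{on }\Omega .
$$
Then the $u_j$ are uniformly bounded on each compact subset of $\Omega$.}
\medskip

No energy bound is assumed, and the metric and dimension are otherwise
arbitrary. For constant $K$, by contrast, blow-up occurs when $n\geq25$
\cite{Br,BM}. On Euclidean domains, estimates of this kind were obtained by
moving planes and spheres, see Chen--Lin \cite{CL} and Zhang \cite{Zh}. We
replace those methods by a local form of Obata's identity \cite{Ob}.

\head{1.7. Plan of the paper.}
Section 2 collects standard facts and constructs admissible wells. Section 3
contains the estimate on the cylindrical ends. Section 4 proves Theorems B
and D(b). Section 5 proves Theorem E, and Section 6 proves Theorems A and
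D(a).

\section{Preliminaries}
{\bf 2.1. Notation and standard facts.}
From now on $n\geq4$, and
$$
a=\frac{n-2}2,\qquad p=\frac{n+2}{n-2},\qquad q=p+1,\qquad
c_n=\frac{n-2}{4(n-1)} .
$$
The set $\Sc(C)$ is invariant under multiplication by positive constants.
Hence, for $g\in C$, we have $K\in\Sc(C)$ if and only if
\begin{equation}\label{eq}
L_gu=Ku^p
\end{equation}
has a smooth positive solution. The letter $c$ denotes positive constants
which may change from line to line. In arguments with sequences they are
independent of the index $j$, which we often omit. Set
$\kappa=(n-2)\mathrm{Vol}(S^{n-1})$.

\begin{Fact}\label{green} {\rm (See \cite{Au,LP}.)}
If $R_g>0$, then $L_g$ has a symmetric Green's function $G$, normalized by
$L_gG(x,\cdot)=\kappa\delta_x$. With $r=\dist(x,y)$, one has
$c^{-1}r^{2-n}\leq G(x,y)\leq cr^{2-n}$, and $r^{n-2}G(x,y)\to1$ uniformly as
$r\to0$. For fixed $x$ and $i\leq2$, one has
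$\nabla^i(G(x,\cdot)-r^{2-n})=o(r^{2-n-i})$.
\end{Fact}

\begin{Fact}\label{epsreg} {\rm (Moser iteration, cf.\ \cite[Section 5]{AB}.)}
For each $b>0$ there are $\eta_0,c>0$ with the following property. Let $u>0$
solve {\rm (\ref{eq})} on a ball $B_{2r}(x)$, $r\leq1$, on which
$0\leq K\leq b$. If $\int_{B_{2r}(x)}u^q\leq\eta_0$, then $u\leq cr^{-a}$ on
$B_r(x)$.
\end{Fact}

\begin{Fact}\label{cgs} {\rm (Caffarelli--Gidas--Spruck \cite{CGS}.)}
Every positive solution of $-\Delta U=n(n-2)U^p$ on $\R^n$ has the form
$U(y)=\lambda^a(\lambda^2+|y-y_0|^2)^{-a}$.
\end{Fact}

\head{2.2. Admissible wells.}
\begin{Lemma}\label{wells}
Let $R_g>0$.
\begin{enumerate}
\item[{\bf (1)}] Let $x$ be coordinates centered at $o\in M$ with
$g_{il}(o)=\delta_{il}$. There is an admissible well which vanishes only at
$o$ and equals $|x|^2$ near $o$.
\item[{\bf (2)}] Let $f$ be an admissible well and $A\geq0$. For all large
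$s$ we have $\Delta_gf^{-s}>Af^{-s}$ on $\{f>0\}$ and $\int_Mf^{-s}=\infty$.
\end{enumerate}
\end{Lemma}
\begin{Proof}
(1) Put $f_1=G(o,\cdot)^{-1/a}$. Away from $o$ we have
$\Delta G=c_nR_gG>0$, so $\Delta f_1<0$ at each critical point of $f_1$
there. By Fact \ref{green}, $f_1=|x|^2+o(|x|^2)$ and
$df_1=d|x|^2+o(|x|)$. Let $\chi$ be a cut-off function equal to $1$ on
$\{|x|\leq\tau\}$ and supported in $\{|x|\leq2\tau\}$, with
$|d\chi|\leq c/\tau$. For small $\tau$, the function
$f=\chi|x|^2+(1-\chi)f_1$ has no critical point in $\{0<|x|\leq2\tau\}$.
Hence it is admissible.

(2) We have $\Delta f^{-s}=sf^{-s-2}\bigl((s+1)|df|^2-f\Delta f\bigr)$. Near
the zeros of $f$ we have $|df|^2\geq c^{-1}f$, and at the other critical
points $-f\Delta f>0$. By compactness, there is $s_1$ such that
$(s+1)|df|^2-f\Delta f\geq c^{-1}f^2$ on $M$ for all $s\geq s_1$. This gives
the first assertion. The second holds for $s\geq n/2$.
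\end{Proof}

\section{Translation along cylindrical ends}
{\bf 3.1. A conformally invariant quadratic form.}
For a vector field $X$ and a function $z$, both smooth, set
$$
Q_X(z)=\int_M\Bigl(Xz+\frac1q(\dv_gX)z\Bigr)L_gz\ d\sigma_g .
$$
Replace $(g,z)$ by $(\phi^{\frac4{n-2}}g,\phi^{-1}z)$. The three factors
under the integral, including the volume form, are multiplied by
$\phi^{-1}$, $\phi^{-p}$ and $\phi^q$. Thus $Q_X(z)$ is unchanged, and so is
the density $zL_gz\,d\sigma_g$. The next lemma is a version of the identities
of Pohozaev and Kazdan--Warner, cf.\ \cite{BoE,Sc}.

\begin{Lemma}\label{poh}
If $u$ solves {\rm (\ref{eq})}, then
\begin{equation}\label{poh1}
Q_X(u)=-\frac1q\int_MX(K)\,u^q\,d\sigma_g .
\end{equation}
For every $z$,
\begin{equation}\label{poh2}
Q_X(z)=\int_M\bigl(S(\nabla z,\nabla z)+Vz^2\bigr)d\sigma_g ,
\end{equation}
where $S$ is the trace-free symmetric part of $\nabla X$ and
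$$
V=-\frac1{2q}\Delta\dv X-c_n\Bigl(\frac12X(R_g)+\frac1nR_g\dv X\Bigr).
$$
\end{Lemma}
\begin{Proof}
For $z=u$ the integrand of $Q_X$ is $\frac1qK\dv(u^qX)$, which gives
(\ref{poh1}). Since $\frac1q=\frac12-\frac1n$, integration by parts gives
\begin{align*}
-\int Xz\,\Delta z&=\int S(\nabla z,\nabla z)-\frac1q\int(\dv X)|dz|^2,\\
-\frac1q\int(\dv X)z\,\Delta z&=\frac1q\int(\dv X)|dz|^2
 -\frac1{2q}\int(\Delta\dv X)z^2 .
\end{align*}
Adding these and integrating the curvature term by parts, we get
(\ref{poh2}).
\end{Proof}

\head{3.2. The punctured manifold.}
Let $\Sigma\subset M$ be finite and nonempty. Choose
$g_\Sigma=e^{2\psi}g$ with Ricci tensor vanishing at the points of $\Sigma$.
For this it suffices that, at these points, $d\psi=0$ and $\nabla^2\psi$ is
the Schouten tensor of $g$. We can take $\psi$ to depend smoothly on $\Sigma$
under small displacements of the points.

Let $r=\dist_{g_\Sigma}(\cdot,\Sigma)$. Choose $r_0$ so small that
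$\{r<3r_0\}$ is a disjoint union of normal balls. Let $\varrho$ be a smooth
positive function on $N=M\setminus\Sigma$ equal to $r$ on $\{r\leq2r_0\}$.
Define
$$
t=-\log\varrho,\qquad \bar g=\varrho^{-2}g_\Sigma,\qquad
X=\zeta(r)\,r\partial_r ,
$$
where $0\leq\zeta\leq1$ is smooth, $\zeta=1$ for $r\leq r_0$ and $\zeta=0$
for $r\geq2r_0$. The field $X$ is smooth on $M$.

On each end of $N$ we have $\bar g=dt^2+h_t$, where the $h_t$ are metrics on
$S^{n-1}$, and $X=-\partial_t$ for large $t$. Let $h_+$ be the unit round
metric and $J=d\sigma_{h_t}/d\sigma_{h_+}$. This is the volume density of
$g_\Sigma$ in normal coordinates, so $\log J=O(r^3)$. Also
$R_{g_\Sigma}=O(r)$, and
$$
c_nR_{\bar g}=r^{a+2}L_{g_\Sigma}(r^{-a})
=a^2+a\,r\partial_r\log J+c_nr^2R_{g_\Sigma}.
$$
Therefore
\begin{equation}\label{asym}
h_t-h_+=O(e^{-2t}),\qquad\log J=O(e^{-3t}),\qquad
c_nR_{\bar g}-a^2=O(e^{-3t}),
\end{equation}
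and the same bounds hold for all derivatives on the cylinder.

\begin{Convention}\label{conv}{\rm
We fix an integer $k$ with $1\leq k\leq a$ and work in one of two settings.
\begin{enumerate}
\item[$\bullet$] \emph{General setting:} $k=1$. We allow a sequence
$\Sigma_j\to\Sigma$ of displacements of $\Sigma$, with $r_0$ fixed. Then
$r,\varrho,X$ refer to $\Sigma_j$.
\item[$\bullet$] \emph{Flat setting:} $g_\Sigma$ is chosen flat on
$\{r<3r_0\}$, and $\Sigma_j=\Sigma$.
\end{enumerate}
The bounds (\ref{asym}) are uniform in $j$, and the manifolds $(N,\bar g)$
are uniformly bi-Lipschitz equivalent. So the constants below do not depend
on $j$.}
\end{Convention}

The general setting arises as follows.
\begin{Lemma}\label{nearwell}
Let $f$ be a well with zero set $\Sigma$, and let $F_j\to f$ in $C^2$. For
small $r_0$ and large $j$ there are sets $\Sigma_j\to\Sigma$ such that
$$
r\partial_rF_j\geq c^{-1}r^2,\qquad F_j\leq cr^2+\max_{\Sigma_j}F_j
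\qquad\mbox{on }\{r\leq2r_0\}.
$$
\end{Lemma}
\begin{Proof}
On a fixed neighborhood of each zero of $f$, the Hessians of the $F_j$ are
uniformly positive definite and bounded. Let $\Sigma_j$ consist of the minima
of $F_j$ in these neighborhoods, and integrate along radial geodesics.
\end{Proof}

\head{3.3. The weighted estimate.}
The field $X$ is not conformal. The next result bounds the error this causes.

\begin{Proposition}\label{key}
There are $c',c''>0$ such that, for all $z\in C^\infty(M)$,
$$
|Q_X(z)|\leq c'\int_M\varrho^{2k}\,zL_gz\,d\sigma_g+c''\|z\|_{L^1(M)}^2 .
$$
\end{Proposition}
\begin{Proof}
Write $\bar g=\phi^{\frac4{n-2}}g$, and put $w=z/\phi$ and $y=e^{-kt}w$. The
function $w$ and its derivatives are $O(e^{-at})$. Hence we may integrate by
parts on $(N,\bar g)$, and (\ref{poh2}) computes $Q_X(z)$ in terms of $w$ and
$\bar g$. All integrals over $N$ refer to $\bar g$.

For large $t$ we have $\nabla X=-\frac12\partial_th_t$ and
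$\dv X=-\partial_t\log J$. Let $d'$ be the differential along the slices. By
(\ref{asym}),
$$
|S(\nabla w,\nabla w)|+|V|w^2\leq
ce^{-2t}|d'w|^2+ce^{-3t}\bigl((\partial_tw)^2+w^2\bigr).
$$
For $k=1$ the right-hand side is at most $c(|dy|^2+e^{-t}y^2)$. In the flat
setting, $S$ and $V$ vanish for large $t$. So in both settings
\begin{equation}\label{k1}
|Q_X(z)|\leq c\int_N\bigl(|dy|^2+e^{-t}y^2\bigr).
\end{equation}
On the other hand, (\ref{asym}) and the inequality $k\leq a$ give
\begin{equation}\label{k2}
\begin{aligned}
\int_M\varrho^{2k}zL_gz\,d\sigma_g=\int_Ne^{-2kt}wL_{\bar g}w
&=\int_N\Bigl(|dy|^2+(c_nR_{\bar g}-k^2|dt|^2)y^2\Bigr)\\
&\geq\int_N|dy|^2-c\int_Ne^{-t}y^2 .
\end{aligned}
\end{equation}
The proposition follows from (\ref{k1}) and (\ref{k2}) once we show that, for
each $\theta>0$,
\begin{equation}\label{k3}
\int_Ne^{-t}y^2\leq\theta\int_N|dy|^2+c_\theta\|z\|_{L^1(M)}^2 .
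\end{equation}
Along each ray of an end we have, for $t\geq t_0$,
$$
y(t)^2\leq2y(t_0)^2+2(t-t_0)\int_{t_0}^\infty(\partial_ty)^2 .
$$
Average over $t_0$ in a fixed unit interval and integrate. For large $\ell$
this gives
$$
\int_{\{t\geq\ell\}}e^{-t}y^2\leq
c\,\ell e^{-\ell}\int_N\bigl(|dy|^2+e^{-t}y^2\bigr).
$$
Fix $\ell$ so that $c\,\ell e^{-\ell}$ is small. On the compact domain
$\{t\leq\ell\}$ we have $|y|\leq c|z|$. There Rellich's theorem gives
$\|y\|_{L^2}^2\leq\theta'\|dy\|_{L^2}^2+c_{\theta'}\|y\|_{L^1}^2$ for each
$\theta'>0$. Adding the two estimates proves (\ref{k3}).
\end{Proof}

\section{Scalar-flat conformal classes}
In this section $R_g=0$, so $L_g=-\Delta_g$. We use Convention \ref{conv}.

\begin{Proposition}\label{null}
Let $2kp<n$ and $0<\delta_j\to0$. Let $K_j\leq\delta_j$ be smooth functions
with
$$
-r\partial_rK_j\geq c^{-1}r^{2k}\ \mbox{ on }\{r\leq2r_0\},\qquad
K_j\leq-c^{-1}\ \mbox{ on }\{r\geq r_0\}.
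$$
Then $K_j\notin\Sc(C)$ for large $j$.
\end{Proposition}
\begin{Proof}
Suppose that (\ref{eq}) has solutions $u=u_j$ along a subsequence. Let
$B=\{r<r_0\}$, let $\bar u$ be the mean value of $u$, and set
$$
T=\Bigl(\int_Br^{2k}u^q\Bigr)^{1/q}>0,\qquad m=\int_M|K|u^p .
$$
Since $X(K)\leq0$ everywhere, (\ref{poh1}) gives
\begin{equation}\label{n1}
T^q\leq c\,Q_X(u).
\end{equation}
H\"older's inequality and the condition $2kp<n$ give
$$
\int_Bu^p\leq T^p\Bigl(\int_Br^{-2kp}\Bigr)^{1/q}\leq cT^p .
$$
Now $\int_MKu^p=0$, and the positive part $K^+$ is supported in $B$. Hence
$m=2\int K^+u^p\leq c\delta T^p$. Also $\int_{M\setminus B}u^p\leq cm$. We
record these bounds as
\begin{equation}\label{n2}
m\leq c\delta T^p,\qquad\bar u\leq cT,\qquad
\int_M\varrho^{2k}Ku^q\leq\delta T^q .
\end{equation}

First apply Proposition \ref{key} to $z=u$. By (\ref{n1}) and (\ref{n2}),
$T^q\leq c\delta T^q+cT^2$. Since $q>2$, the numbers $T$ are bounded.

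Next apply it to $z=u-\bar u$. We have $L_gz=Ku^p$, so Green's formula for
$\Delta_g$ gives $\|z\|_{L^1}\leq cm$. Furthermore,
$$
\int_M\varrho^{2k}zL_gz\leq\delta T^q+c\,\bar um,\qquad
Q_X(u)-Q_X(z)=\frac{\bar u}q\int_M(\dv X)Ku^p\leq c\,\bar um .
$$
Therefore
$$
T^q\leq c\,(\delta T^q+\bar um+m^2)\leq c\,\delta\,T^q(1+\delta T^{p-1}).
$$
This is impossible, because $T$ is positive and bounded while $\delta\to0$.
\end{Proof}

\begin{Proof}[Proof of Theorem B]
Otherwise there are $K_j\in\Sc(C)$ with $K_j\to-f$ in $C^2$. Apply Lemma
\ref{nearwell} to $F_j=-K_j$. Since $2p<n$ for $n\geq5$, Proposition
\ref{null} with $k=1$ gives a contradiction.
\end{Proof}

\begin{Proof}[Proof of Theorem D(b)]
Use the flat setting with $\Sigma=\{o\}$. The hypothesis on $k$ says that
$2kp<n$, and it implies $k\leq a$. Let $f$ be a well which vanishes only at
$o$ and equals $r^2$ on $\{r\leq2r_0\}$. By Proposition \ref{null}, the
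function $K=\delta-f^k$ has the required properties for small $\delta>0$.
\end{Proof}

\section{A priori bounds}
In this section $R_g>0$, and all balls and distances refer to $g$.

\head{5.1. A local Obata inequality.}
Let $u>0$ solve (\ref{eq}) on an open set, and put $v=u^{-1/a}$. The metric
$\hat g=v^{-2}g$ has scalar curvature $K/c_n$. Let $E$ and $\hat E$ be the
trace-free Ricci tensors of $g$ and $\hat g$, and let ${}^\circ$ denote the
trace-free part. Then $\hat E=E+(n-2)v^{-1}(\nabla^2v)^\circ$, or
equivalently
$$
P(u):=u^2\hat E=u^2E-2u(\nabla^2u)^\circ+\frac{2n}{n-2}(du\otimes du)^\circ .
$$
Set $b_0=\max_M|E|^2/(4(n-2))$.

\begin{Lemma}\label{obata}
We have
$$
\dv\Bigl(P(u)\nabla v+\frac2nv^{1-n}\nabla K\Bigr)\geq
\frac2nv^{1-n}\Delta K-b_0v^{3-n}.
$$
\end{Lemma}
\begin{Proof}
The contracted Bianchi identity for $\hat g$ reads
$\dv_{\hat g}\hat E=\frac{n-2}{2n}dR_{\hat g}$. In terms of $g$ it becomes
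$\dv P(u)=\frac{2(n-1)}nv^{-n}dK$. Hence the terms containing
$\langle dK,dv\rangle$ cancel, and the divergence equals
$\langle P(u),\nabla^2v\rangle+\frac2nv^{1-n}\Delta K$. Finally,
$$
\langle P(u),\nabla^2v\rangle
=\frac{v^{3-n}}{n-2}\langle\hat E,\hat E-E\rangle\geq-b_0v^{3-n}.
$$
\end{Proof}

For a geodesic ball $B_s$ with outward unit normal $\nu$, define the flux
$$
\Phi_s(u)=\int_{\partial B_s}P(u)(\nabla v,\nu).
$$

\begin{Lemma}\label{flux}
Let $G_x$ be either $G(x,\cdot)$ on $M$, or $|y|^{2-n}$ on $\R^n$ with
$x=0$. Let $h$ be smooth near $x$. Then, for balls centered at $x$,
$$
\lim_{s\to0}\bigl(\Phi_s(G_x+h)-\Phi_s(G_x)\bigr)=-4(n-1)\kappa\,h(x).
$$
On $\R^n$ we have $\Phi_s(G_x)=0$. On $M$, if $n=4$, we have
$\Phi_s(G_x)\leq b_1:=b_0\max_{x}\int_MG_x$.
\end{Lemma}
\begin{Proof}
On $\R^n$ the function $v=|y|^2$ has pure trace Hessian, so $P(G_x)=0$. By
Fact \ref{green}, in both cases $P(G_x)=o(r^{2-2n})$, where
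$r=\dist(x,\cdot)$. Adding $h$ to $G_x$ changes
$\nabla v=2r\partial_r+o(r)$ by $O(r^{n-1})$. This change, paired with
$P(G_x)$, contributes $o(1)$ to the flux. Moreover,
$$
P(G_x+h)-P(G_x)=-2h(x)(\nabla^2G_x)^\circ+O(r^{1-n}),
$$
and $(\nabla^2G_x)^\circ(\partial_r,\partial_r)=((n-1)(n-2)+o(1))r^{-n}$.
This gives the limit. For the last assertion, integrate Lemma \ref{obata}
with $u=G_x$ and $K=0$ over $M\setminus B_s$, noting that $v^{3-n}=G_x$ when
$n=4$.
\end{Proof}

\head{5.2. Proof of Theorem E.}
Let $I_n=\int_{\R^n}(1+|y|^2)^{1-n}dy$. We take $A=0$ for $n\geq5$ and
$A=b_1/(4I_4)$ for $n=4$. Suppose that the conclusion fails. We pass to
subsequences freely. Then $u_j\to\infty$ along points converging to some
$x_*\in\Omega$. The selection of a bubble and of its neck below follows a
familiar scheme, cf.\ \cite{CL,LZ}.

Fix a small ball $D=B_{3\sigma}(x_*)$ with $\overline D\subset\Omega$ and
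$3\sigma<1$. Let $\Theta_j$ be the maximum of
$\dist(\cdot,\partial D)^nu_j$ on $D$. Let it be attained at $x_j$, at
distance $d_j$ from $\partial D$. Then $\Theta_j\to\infty$. We may assume
that $x_j\to x_\infty\in\overline D$. Multiplying $K_j$ and $u_j$ by fixed
constants, we may also assume that $K_\infty(x_\infty)=n(n-2)$.

By Fact \ref{epsreg}, $\int_{B_{2\sigma}(x_*)}u^q\geq\eta_0$ for large $j$.
On this ball $u\leq c\Theta$, so $\int_MKu^p\geq(c\Theta)^{-1}$. Green's
formula reads
$$
u(x)=\int_MG(x,y)\,d\mu(y),\qquad d\mu=\kappa^{-1}Ku^p\,d\sigma_g\geq0 ,
$$
and hence
\begin{equation}\label{e1}
\min_Mu\geq(c\Theta)^{-1}.
\end{equation}

We have $u\leq2^nu(x_j)$ on $B_{d/2}(x_j)$, and $d^au(x_j)\to\infty$. Rescale
at $x_j$ and apply elliptic estimates and Fact \ref{cgs}. After moving $x_j$
by $O(u(x_j)^{-1/a})$, we obtain scales $\ep=\ep_j$ with $\ep/d\to0$ such
that
\begin{equation}\label{e2}
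\ep^au(\exp_{x_j}(\ep y))\to(1+|y|^2)^{-a}\quad\mbox{in }C^2_{\rm loc}(\R^n),
\end{equation}
\begin{equation}\label{e3}
u\leq c\ep^{-a}\ \mbox{ on }B_{d/3}(x_j),\qquad\ep^a\Theta\leq cd^n .
\end{equation}
For the rest of this section, balls are centered at $x_j$ and
$r=\dist(x_j,\cdot)$.

Fix a small $\eta\in(0,1)$, to be chosen in Claim \ref{neck}. Let
$\rho=\rho_j$ be the largest number in $(0,d/3]$ such that
\begin{equation}\label{e4}
\min_{\partial B_s}u\leq(1+\eta)\ep^as^{2-n}\quad\mbox{for all }0<s\leq\rho .
\end{equation}
By (\ref{e2}), $\rho/\ep\to\infty$. By (\ref{e1}), (\ref{e3}) and
(\ref{e4}), $\rho^{n-2}\leq cd^n$. In particular $\rho/d\to0$ if $d\to0$. So
one of the following holds along a subsequence.
\begin{enumerate}
\item[{\bf (I)}] $\rho\to0$ and $\rho<d/3$. Then equality holds in
(\ref{e4}) at $s=\rho$.
\item[{\bf (II)}] $\rho\to\rho_\infty>0$.
\end{enumerate}

\begin{Claim}\label{neck}
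If $\eta$ is small, there is $\theta\in(0,1)$ such that
$u\leq c\,\ep^a(\ep+r)^{2-n}$ on $B_{\theta\rho}$ for large $j$.
\end{Claim}
\begin{Proof}
Let $\theta$ be small, and apply Green's formula at a minimum point of $u$ on
$\partial B_s$, where $s=\sqrt\theta\rho$. By Fact \ref{green}, the kernel is
at least $(1-o(1))s^{2-n}$ on $B_{3\theta\rho}$, where $o(1)\to0$ as
$\theta\to0$, uniformly in $j$. So (\ref{e4}) gives
$\mu(B_{3\theta\rho})\leq(1+2\eta)\ep^a$ for some $\theta=\theta(\eta)$.

The limit $U$ in (\ref{e2}) satisfies $n(n-2)\int U^p=\kappa$. Hence
$\mu(B_{\ell\ep})\geq(1-\eta)\ep^a$ for some $\ell=\ell(\eta)$ and all large
$j$. Together with (\ref{e3}), this gives
$$
\int_{B_{3\theta\rho}\setminus B_{\ell\ep}}u^q
\leq c\,\ep^{-a}\mu(B_{3\theta\rho}\setminus B_{\ell\ep})\leq c\,\eta ,
$$
with $c$ independent of $\eta$. Choose $\eta$ with $c\eta\leq\eta_0$. By Fact
\ref{epsreg}, $r^2Ku^{p-1}\leq c$ for $2\ell\ep\leq r\leq2\theta\rho$. The
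Harnack inequality therefore holds with a uniform constant on the spheres
$\partial B_s$ with $3\ell\ep\leq s\leq\theta\rho$. On these spheres the
claim follows from (\ref{e4}), and on $B_{3\ell\ep}$ it follows from
(\ref{e2}).
\end{Proof}

\begin{Claim}\label{limit}
In case {\rm (I)}, the functions $\ep^{-a}\rho^{n-2}u(\exp_{x_j}(\rho y))$
converge to $\Gamma=|y|^{2-n}+h$ with $h(0)>0$. In case {\rm (II)}, the
functions $\ep^{-a}u$ converge to $\Gamma=G_{x_\infty}+h$ with $h\geq0$. In
both cases $h$ is smooth near the pole, and the convergence is
$C^2_{\rm loc}$ on a punctured neighborhood of the pole.
\end{Claim}
\begin{Proof}
Write $u=u'+u''$, where $u'$ is the Green potential of
$\mu|_{B_{\theta\rho}}$. By Claim \ref{neck}, the density of $\ep^{-a}\mu$ on
$B_{\theta\rho}$ is at most $c\,\ep^2(\ep+r)^{-n-2}$. By (\ref{e2}) and
dominated convergence, its total mass there tends to $1$. Since
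$\ep/\rho\to0$, the normalized functions $u'$ converge to $|y|^{2-n}$ in case
(I) and to $G_{x_\infty}$ in case (II). The convergence is locally uniform on
the whole complement of the pole.

We have $0\leq u''\leq u$ and $L_gu''\geq0$ on $M$, and $L_gu''=0$ on
$B_{\theta\rho}$. By Claim \ref{neck} and the maximum principle, the
normalized functions $u''$ are bounded on $B_{\theta\rho}$. So they
subconverge near the pole to a smooth $h\geq0$. Elliptic estimates for
(\ref{eq}) upgrade the convergence of the sum to $C^2_{\rm loc}$.

In case (I), equality in (\ref{e4}) shows that
$\ep^{-a}\rho^{n-2}u''\geq\eta/2$ on $\partial B_\rho$ for large $j$. The
solution of $L_g\psi=0$ on $B_\rho$ with boundary value $1$ tends uniformly
to $1$, because $\rho\to0$. Comparison with it gives $h(0)\geq\eta/2$.
\end{Proof}

Now fix a small $s\in(0,\theta)$ and integrate Lemma \ref{obata} over
$B_{s\rho}$. Since $\Delta K>0$ on $\overline D$ for large $j$, Fatou's lemma
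and (\ref{e2}) give
$$
\int_{B_{s\rho}}v^{1-n}\Delta K\geq
\bigl(I_n\Delta K_\infty(x_\infty)-o(1)\bigr)\ep .
$$
By Claim \ref{neck}, $v^{-1}\leq c\,\ep(\ep+r)^{-2}$. Using $n\geq4$, we get
$$
\int_{B_{s\rho}}v^{3-n}\leq c\int_0^{s\rho}\ep^{n-3}(\ep+r)^{5-n}dr
\leq c\,\ep s^2\rho^2
$$
for large $j$, with $c$ independent of $s$. The boundary term containing
$\nabla K$ is $O((\ep/\rho)^{n-1})$. Thus
\begin{equation}\label{e5}
\Bigl(\frac2nI_n\Delta K_\infty(x_\infty)-cs^2\rho^2-o(1)\Bigr)\ep
\leq\Phi_{s\rho}(u)+O\bigl((\ep/\rho)^{n-1}\bigr).
\end{equation}
The flux is homogeneous of degree $(n-3)/a$ in $u$, and it scales with the
power $n-4$ of length.

\emph{Case (I).} By Claim \ref{limit}, the right-hand side of (\ref{e5}) is
$\ep^{n-3}\rho^{2-n}(\Phi_s(\Gamma)+o(1))$. By Lemma \ref{flux},
$\Phi_s(\Gamma)<0$ for small $s$. But the left-hand side is positive for
large $j$, a contradiction.

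\emph{Case (II).} The right-hand side of (\ref{e5}) is
$\ep^{n-3}(\Phi_{s\rho_\infty}(\Gamma)+o(1))$. Divide by $\ep$, let
$j\to\infty$, and then let $s\to0$. For $n\geq5$ we obtain
$\Delta K_\infty(x_\infty)\leq0$. For $n=4$, Lemma \ref{flux} and $h\geq0$
give $\frac12I_4\Delta K_\infty(x_\infty)\leq b_1$, while
$K_\infty(x_\infty)=8$. In both cases
$\Delta K_\infty(x_\infty)\leq AK_\infty(x_\infty)$, contrary to the
hypothesis. Theorem E is proved. \hfill$\Box$

\section{Positive conformal classes}
Choose $g\in C$ with $R_g>0$, and let $A$ be the constant of Theorem E. We
return to the notation of Section 3 and Convention \ref{conv}.

\begin{Proposition}\label{pos}
Let $0<\delta_j\to0$ and $\omega_j=r^{2k}/(r^{2k}+\delta_j)$. Let $K_j>0$ be
smooth functions such that
\begin{enumerate}
\item[{\bf (i)}] $K_j\to K_\infty$ in $C^2_{\rm loc}(M\setminus\Sigma)$,
where $K_\infty>0$, $\Delta_gK_\infty>AK_\infty$ and $\int K_\infty=\infty$;
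\item[{\bf (ii)}] $-r\partial_rK_j\geq c^{-1}\omega_jK_j$ on
$\{r\leq2r_0\}$.
\end{enumerate}
Then $K_j\notin\Sc(C)$ for large $j$.
\end{Proposition}
\begin{Proof}
Suppose that (\ref{eq}) has solutions $u=u_j$ along a subsequence. Set
$$
d\nu=Ku^p\,d\sigma_g,\qquad m=\nu(M),\qquad
W=\int_{\{r<r_0\}}\omega Ku^q\,d\sigma_g .
$$
By Green's formula and Fact \ref{green}, $\min u\geq m/c$ and
$\|u\|_{L^1}\leq cm$. In particular $m\geq(m/c)^p\int K$. Since
$\int K_j\to\infty$ by Fatou's lemma, it follows that $m\to0$.

By Theorem E, the potentials $Ku^{p-1}$ are locally uniformly bounded on
$M\setminus\Sigma$. The Harnack inequality and the $L^1$ bound then give, for
each $\tau\in(0,r_0)$ and large $j$,
\begin{equation}\label{p1}
u\leq c_\tau m\quad\mbox{on }\{r\geq\tau\}.
\end{equation}
We show that $W/m^2$ is bounded, and also that it tends to infinity.

\emph{Upper bound.} By (ii), (\ref{poh1}) and Proposition \ref{key},
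$$
W\leq c\,Q_X(u)\leq c\int_M\varrho^{2k}Ku^q+cm^2 .
$$
On $\{r<\tau\}$ we have $\varrho^{2k}\leq(\tau^{2k}+\delta)\omega$. On the
rest of $M$ we use (\ref{p1}). This gives
$$
W\leq c(\tau^{2k}+\delta)W+c_\tau m^q+cm^2 .
$$
Fixing $\tau$ small, we conclude that $W\leq cm^2$ for large $j$.

\emph{Lower bound.} Now let $\tau\in(0,r_0)$ be arbitrary. By (\ref{p1}),
$\nu(\{r\geq\tau\})\leq c_\tau m^p=o(m)$. So for large $j$ one of the balls
$B$ forming $\{r<\tau\}$ has $\nu(B)\geq m/(2|\Sigma|)$. We may also assume
that $\delta\leq\tau^{2k}$. If $x,y\in B$ and $r(y)\leq r(x)$, then
$G(x,y)\geq c^{-1}r(x)^{2-n}$. Since $2k\leq n-2$, it follows that
$$
\omega(x)G(x,y)\geq\frac{r(x)^{2k+2-n}}{2c\,\tau^{2k}}
\geq\frac{\tau^{2-n}}{2c}.
$$
Such pairs carry at least half of the measure $\nu\times\nu$ of $B\times B$.
Therefore
$$
W\geq\int_B\omega u\,d\nu\geq
\kappa^{-1}\int_B\int_B\omega(x)G(x,y)\,d\nu(y)\,d\nu(x)
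\geq c^{-1}\tau^{2-n}m^2 ,
$$
with $c$ independent of $\tau$. For small $\tau$ this contradicts the upper
bound.
\end{Proof}

\begin{Proof}[Proof of Theorem A]
Take $s$ as in Lemma \ref{wells}(2). If no neighborhood $\mathcal U$ works,
there are smooth positive $F_j\to f$ in $C^2$ with $K_j=F_j^{-s}\in\Sc(C)$.
Take $\Sigma_j$ from Lemma \ref{nearwell}, and put
$\delta_j=\max_{\Sigma_j}F_j$, so that $0<\delta_j\to0$. Then
$$
-r\partial_rK_j=s\,\frac{r\partial_rF_j}{F_j}\,K_j
\geq c^{-1}\frac{r^2}{r^2+\delta_j}\,K_j\quad\mbox{on }\{r\leq2r_0\}.
$$
This contradicts Proposition \ref{pos} with $k=1$ and $K_\infty=f^{-s}$.
\end{Proof}

\begin{Proof}[Proof of Theorem D(a)]
Use the flat setting with $\Sigma=\{o\}$, where $g_\Sigma=g$ at $o$. By Lemma
\ref{wells}(1), after shrinking $r_0$, there is an admissible well $f$ which
vanishes only at $o$ and equals $r^2$ on $\{r\leq2r_0\}$. Fix a large $s$,
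and for $0<\delta_j\to0$ put $K_j=(f^k+\delta_j)^{-s}$. Then
$-r\partial_rK_j=2ks\,\omega_jK_j$ on $\{r\leq2r_0\}$. By Lemma
\ref{wells}(2), the limit $K_\infty=f^{-ks}$ satisfies condition (i) of
Proposition \ref{pos}. Hence $K_j\notin\Sc(C)$ for large $j$. The only
maximum point of $K_j$ is $o$, and $K_j(o)-K_j=O(r^{2k})$.
\end{Proof}

\noindent
{\bf Remark.} The $C^2$-topology in Theorem A cannot in general be replaced
by the $C^1$-topology. A $C^1$-small change makes any smooth function
constant near a maximum point. So by \cite{ES}, if $C$ is positive, locally
conformally flat and not the round sphere, then $\Sc(C)$ is $C^1$-dense in
the set of functions satisfying (P).

\end{document}
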